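\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construct}[thm]{Construction}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\mathbb D}
\def\homeo{\mathrm{Homeo}}
\def\eu{\mathrm{eu}}
\def\hat{\widehat}
\def\eps{\varepsilon}

\title{Invariant measures, analytic actions, and the planar Euler class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Milnor--Wood inequality for the plane. If a closed surface group of genus $g\ge1$ acts on $\R^2$ by orientation-preserving homeomorphisms and preserves an infinite Radon measure, then its Euler number is at most $2g-2$ in absolute value. Every value in this range occurs for area-preserving actions. If the group preserves a finite measure other than a point mass, then its Euler number is zero.

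Without an invariant measure, no amount of regularity gives a bound: every integer is the Euler number of a real analytic action of the genus $2$ surface group. This answers a question of Calegari.
\end{abstract}

\maketitle

\section{Introduction}

What must a group of homeomorphisms of the plane preserve if its Euler class is to behave like that of a group acting on the circle?

On the circle, the Euler number of an action of a genus $g$ surface group is at most $2g-2$ in absolute value \cite{Milnor,Wood}. Calegari \cite{Cal} showed that on the plane there is no such bound, even for $C^\infty$ actions in genus $2$. He also proved that $C^1$ actions of $\Z\oplus\Z$ have Euler number zero, although an example of Bestvina shows that $C^0$ actions need not. He asked whether the Euler class becomes bounded for real analytic diffeomorphisms, and how far the rigidity of $\Z\oplus\Z$ extends. Since then, Mann \cite{Mann} has found unbounded Euler classes in dimension $3$, and Fournier-Facio, Monod and Nariman \cite{FMN} have proved that the groups of orientation-preserving $C^r$ diffeomorphisms of $\R^n$ are boundedly acyclic for $0\le r\le\infty$. These constructions depend on cutting maps off, and do not reach the analytic category.

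We show that analyticity gives no bound, and that an invariant measure gives the best possible one, with no smoothness at all.

Invariant measures are known to kill Euler classes in some compact situations. Hirsch and Thurston \cite{HT} treat foliated bundles with compact fibre. For area-preserving diffeomorphisms of the \emph{closed} disk, the real Euler class vanishes by Tsuboi's formula for the Calabi invariant \cite{Tsuboi}; see also Bowden \cite{Bowden}. That argument amounts to averaging a winding number. For homeomorphisms, or near the end of the plane, winding numbers need not be integrable, and for an infinite measure the Euler class need not vanish. We therefore replace winding numbers by quasimorphisms of random braids, built from Lagrangian spectral invariants.

\subsection{Statement of results}

All actions preserve orientation. We write $\Sigma_g$ for the closed oriented surface of genus $g\ge1$, and $\eu(\rho)$ for the Euler number of an action $\rho$ of $\pi_1(\Sigma_g)$ on $\R^2$. A Radon measure is a Borel measure which is finite on compact sets. It may have atoms, and need not have full support.

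Section 2 collects standard material on the Euler class and braids. Section 3 constructs the quasimorphisms. Section 4 proves our two main theorems.

\begin{thmA}
If $\rho\colon\pi_1(\Sigma_g)\to\homeo^+(\R^2)$ preserves a Radon measure of infinite total mass, then
$$|\eu(\rho)|\le 2g-2.$$
Every integer in this range is attained by a real analytic action preserving Lebesgue measure.
\end{thmA}

\begin{thmB}
If $\rho\colon\pi_1(\Sigma_g)\to\homeo^+(\R^2)$ preserves a nonzero finite Borel measure which is not concentrated at one point, then $\eu(\rho)=0$.
\end{thmB}

The exception is necessary, since Bestvina's actions of $\Z\oplus\Z$ fix the origin and have arbitrary Euler number \cite[\S4.2]{Cal}. Thus the possible Euler numbers are now known for each of the three kinds of invariant Radon measure: point masses, other finite measures, and infinite measures.

It follows that the real Euler class of the group of area-preserving homeomorphisms of $\R^2$ is bounded, with norm exactly $1/2$. It also follows that, given an invariant Radon measure other than a point mass, Calegari's vanishing theorem for $\Z\oplus\Z$ holds with real coefficients for every amenable group of homeomorphisms (Corollary~\ref{groups}).

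Section 5, which uses only \S2.1, answers the question about analytic actions posed in \cite[\S4.2]{Cal}.

\begin{thmC}
For every $g\ge2$ and every integer $n$ there is an action of $\pi_1(\Sigma_g)$ on $\R^2$ by real analytic diffeomorphisms with Euler number $n$.
\end{thmC}

By \cite[Theorem D]{Cal}, the restriction on the genus cannot be removed.

\subsection{Acknowledgements}

Several ideas used here are due to others. Averaging braid quasimorphisms over configurations goes back to Gambaudo and Ghys \cite{GG}; see also \cite{BM}. Area forms concentrated near punctures are used by Khanevsky \cite{Kh}, and link spectral invariants are applied to braids by Morabito \cite{Mor}. Monzner, Vichery and Zapolsky \cite{MVZ} observed that a bound on the Lagrangian spectral norm produces a quasimorphism. Such bounds, for Lagrangians in disk bundles, were proved by Shelukhin \cite{Sh}, Guillermou and Vichery \cite{GV}, and Viterbo \cite{V2}. Our one-sided bound, Proposition~\ref{onesided}, adapts the idea in the last two papers of comparing a Lagrangian with its translates. Theorem B rests on the quasimorphisms of small defect of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CG1,CG2}. The proof of Theorem C starts from the twist and dilation of Bestvina and Calegari.

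\section{The Euler class and braids}

This section fixes notation and recalls some plane topology.

\subsection{Lifts and Euler numbers}

The group $G=\homeo^+(\R^2)$ is homotopy equivalent to $SO(2)$ by Kneser's theorem. Its universal cover $\hat G$ consists of homotopy classes of isotopies starting at the identity. Let $z\in\hat G$ be the full rotation. Given an action $\rho$, choose lifts to $\hat G$ of the images of the standard generators. Then
$$\prod_{i=1}^g[\hat a_i,\hat b_i]=z^{\eu(\rho)}.$$
The Euler number changes sign with the orientation of $\Sigma_g$, and is multiplied by the degree under finite covers.

Put $C=\R^2\setminus\{0\}$. An element of $\hat G$ is the same as a homeomorphism together with a lift of its germ at infinity to the universal cover of $C$; compare \cite[\S4.1]{Cal}. The preimage $\hat G_0$ of the stabilizer of $0$ is the group of lifts of homeomorphisms in that stabilizer to the whole universal cover. We call $h\in\hat G_0$ \emph{trivial on} $E\subset C$ if this lift is the identity over $E$. An element has \emph{compact support} in an open set if it is represented by an isotopy with compact support there. Round circles and disks are centred at $0$.

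The following facts are standard consequences of the Schoenflies theorem, the Alexander trick, and the fragmentation lemma \cite{EK}.

\begin{lem}\label{topology}
\begin{enumerate}
\item An element of $\hat G_0$ which is trivial on one side of a round circle is represented by an isotopy which is stationary on that side.
\item Each $\hat a\in\hat G$ can be written $\hat a=ua'$, where $u$ has compact support in $\R^2$, and $a'\in\hat G_0$ is trivial near $0$.
\item If $a'\in\hat G_0$ is trivial near $0$ and $B$ is a closed round disk, then $a'=fh$, where $f$ has compact support in $C$, and $h$ is trivial on $B\setminus\{0\}$.
\item Given a cover of an open set $U$ by open disks, every element with compact support in $U$ is a finite product of elements with compact support in these disks.
\end{enumerate}
\end{lem}

\begin{lem}\label{twopoints}
If $\rho$ preserves a finite set with at least two points, then $\eu(\rho)=0$.
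\end{lem}

\begin{proof}
After passing to a finite cover, $\rho$ fixes two points $x,y$. On the preimage in $\hat G$ of their stabilizer, the number of turns made by the vector from $x$ to $y$ is a homomorphism to $\Z$. It sends $z$ to $1$ and commutators to $0$.
\end{proof}

\subsection{The braid traced by a configuration}

We use coordinates $(\theta,r)\in\R/\Z\times(0,\infty)$ on $C$, where $\theta$ is the angle. For infinite measures we will take $r=|x|$, and for finite measures $r=1/|x|$. Unless a choice is specified, statements apply to both.

Let $A_N$ and $B_N$ be the braid groups on $N$ strands of $C$ and of $\R^2$, based at the points $(0,i-\frac12)$, $1\le i\le N$. Inclusion gives a map $A_N\to B_N$. Adding a stationary strand with large $r$ gives a map $A_N\to A_{N+1}$, and we let $A$ be the direct limit.

Let $X\subset C$ be a \emph{configuration} of $N$ points. Order it lexicographically by $(r,\theta)$, with $\theta\in[0,1)$, and move its $i$th point linearly to $(0,i-\frac12)$. No collisions occur. We call this path the \emph{combing} of $X$. Any path of configurations closes up to a braid by means of the combings of its endpoints.

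Applying this to an isotopy, we get a braid $\beta(f,X)\in A_N$ for $f\in\hat G_0$. For $f\in\hat G$ we get a braid in $B_N$, denoted in the same way, provided $fX\subset C$. These braids are Borel functions of $X$, and
$$\beta(fh,X)=\beta(f,hX)\,\beta(h,X).$$

\begin{defn}
A braid $\beta\in A_N$ \emph{splits at $k$} if it has a representative in which the first $k$ strands always have smaller $r$ than the others. In that case $w_k(\beta)$ denotes the total change in $\theta$ along these $k$ strands. A braid is \emph{planar} if it is supported in a disk contained in $C$.
\end{defn}

\begin{lem}\label{split}
Let $h\in\hat G_0$, and let $X$ have at least $k$ points.
\begin{enumerate}
\item If $h$ is trivial on $\{r\le R\}$ and $X$ has at least $k$ points there, then $\beta(h,X)$ splits at $k$, with $w_k=0$.
\item If $h$ is trivial on $\{r\ge R\}$ and $X$ has at most $k$ points in $\{r<R\}$, then $\beta(h,X)$ splits at $k$, and $w_k$ is the same for all such $k$.
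\item The braid $\beta(z,X)$ splits at $k$, with $w_k=k$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2), use the isotopy of Lemma~\ref{topology}(1). Stationary points do not wind, and stationary points with equal $r$ can be separated without changing the braid. In (3) the braid is the full rotation of the base configuration.
\end{proof}

\section{Quasimorphisms on braid groups}

Here we construct a function on $A$ which measures the winding of the first $k$ strands, with an error of at most $k$ however complicated the braid. We also construct a companion function on $B_N$. Both are limits of invariants of area-preserving diffeomorphisms.

\subsection{A one-sided bound for the spectral norm}

Give $T^*S^1=\R/\Z\times\R$ coordinates $(\theta,p)$ and the area form $dp\wedge d\theta$. The flow of a Hamiltonian $H_s$, $0\le s\le 1$, satisfies $\dot\theta=\partial H_s/\partial p$. We recall the facts we need from \cite{V1} and \cite[\S2]{MVZ}. Homology has coefficients in $\Z/2$.

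An embedded curve $L$ which is Hamiltonian isotopic to the zero section has a \emph{generating function} $S\colon S^1\times\R^j\to\R$. This function equals a nondegenerate quadratic form $Q(\xi)$ outside a compact set, and $(\theta,\xi)\mapsto(\theta,\partial_\theta S)$ maps $\{\partial_\xi S=0\}$ diffeomorphically onto $L$. Homology relative to a very negative sublevel set of $S$ is the homology of $S^1$, shifted by the index of $Q$. Let $c_-(S)$ and $c_+(S)$ be the infimal levels whose sublevel sets carry the bottom and the top class. The same definition applies over a torus. Duality and the K\"unneth formula give
\begin{equation}\label{kunneth}
c_+\bigl(S(\theta,\xi)-S(\theta',\xi')\bigr)=c_+(S)+c_+(-S)=c_+(S)-c_-(S).
\end{equation}

\begin{thm}[Viterbo; Monzner--Vichery--Zapolsky]\label{ell}
There is a real function $\ell$ on the group of compactly supported Hamiltonian diffeomorphisms of $T^*S^1$ with the following properties, where $\phi$ is generated by $H$.
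\begin{enumerate}
\item $\ell(\phi\psi)\le\ell(\phi)+\ell(\psi)$.
\item $|\ell(\phi)|\le\int_0^1\max|H_s|\,ds$.
\item If each $H_s$ is a constant $h_s$ on the zero section, then $\ell(\phi)=\int_0^1h_s\,ds$.
\item $\ell(\phi)+\ell(\phi^{-1})=c_+(S)-c_-(S)$, for any generating function $S$ of the image under $\phi$ of the zero section.
\end{enumerate}
\end{thm}

The next proposition needs no upper bound on $p$. Its constant, which is optimal already for graphs, is the source of the constant in Theorem A.

\begin{prop}\label{onesided}
If $L\subset\{p>-t\}$, then $c_+(S)-c_-(S)\le t$.
\end{prop}

\begin{proof}
Let $F=S^1\times\R^j\times\R^j$, and define $W$ on $S^1\times F$ by
$$W(s,\theta,\xi,\xi')=W_s(\theta,\xi,\xi')=S(\theta+s,\xi)-S(\theta,\xi').$$
By \eqref{kunneth} and a change of coordinates on the torus, we must show that $c_+(W)\le t$. We make two observations.

First, \emph{the only critical value of $W_0$ is $0$}. At a critical point, $(\theta,\xi)$ and $(\theta,\xi')$ both lie in $\{\partial_\xi S=0\}$ and map to the same point of $L$. Since $L$ is embedded, $\xi=\xi'$.

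Second, at a critical point of any $W_s$, the derivative $\partial_sW=\partial_\theta S(\theta+s,\xi)$ is the $p$--coordinate of a point of $L$. Hence $-\partial_sW<t$ on a neighbourhood of the compact set of all such points. Outside this neighbourhood $|\nabla W_s|$ is bounded below, and $\partial_sW$ is bounded everywhere. So for a large constant $\Lambda$, the vector field
$$V=-\partial_s-\Lambda\nabla W_s$$
satisfies $dW(V)\le t$ everywhere. It has linear growth, so it is complete.

From now on chains are taken relative to a very negative sublevel set. Fix $\delta>0$. By the first observation, the top class of the fibre $\{0\}\times F$ is represented by a cycle $Z$ in $\{W_0\le\delta\}$. Flow $Z$ along $V$ for time $1$. It sweeps out a chain $T$ in $\{W\le t+\delta\}$, and returns to the same fibre as a cycle $Z'$. At each time the moving cycle represents the top class of the fibre containing it; in particular $Z'$ does.

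Since $W_0$ has no positive critical values, $Z$ and $Z'$ are already homologous in $\{W_0\le t+\delta\}$, by some chain $T'$. The cycle $T+T'$ meets the fibre $s=\frac12$ in its top class, so it represents the top class of $S^1\times F$. Therefore $c_+(W)\le t+\delta$.
\end{proof}

Consider now the time-one maps of compactly supported area-preserving isotopies of the half cylinder $\{p>-t\}$. Their Hamiltonians can be normalized to vanish near $p=-t$, and are then constant for large $p$. Cut the Hamiltonian off by a function of $p$, above the support of the isotopy, and apply $\ell$. This composes the map with a distant twist, determined by its flux. By (1) and (3), the value of $\ell$ does not depend on the cutoff. We obtain:

\begin{cor}\label{halfcylinder}
On this group of maps of $\{p>-t\}$, the function $\ell$ satisfies (1)--(3) of Theorem~\ref{ell}, and also $\ell(\phi)+\ell(\phi^{-1})\le t$.
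\end{cor}

\subsection{Link quasimorphisms}

Recall that the \emph{defect} of a function $\Phi$ on a group is $\sup|\Phi(\phi\psi)-\Phi(\phi)-\Phi(\psi)|$. A quasimorphism has finite defect, and a homogeneous one is invariant under conjugation. The following is \cite[Theorems 7.6 and 7.7]{CG1}, in the form recorded in \cite[\S2.2.2]{CG2}. We have rescaled the area, and added a multiple of the Calabi homomorphism so as to use compactly supported Hamiltonians.

\begin{thm}[Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini, Smith]\label{link}
Let $\D$ be the complement of a point in a sphere of area $N$. Let $L_1,\dots,L_d\subset\D$ be disjoint circles cutting the sphere into regions of equal area. There is a homogeneous quasimorphism $\Phi$, of defect at most $2N/d$, on the group of compactly supported area-preserving diffeomorphisms of $\D$, with the following properties. If $\phi$ is generated by a compactly supported Hamiltonian $H$, then
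\begin{enumerate}
\item $|\Phi(\psi\phi)-\Phi(\psi)|\le\int_0^1\max|H_s|\,ds$ for all $\psi$;
\item if each $H_s$ is constant on each $L_i$, then $\Phi(\phi)=\frac1d\sum_i\int_0^1H_s(L_i)\,ds$.
\end{enumerate}
\end{thm}

\subsection{From area forms to braids}

\begin{prop}\label{mu}
For each $k\ge1$ there is a function $\mu_k\colon A\to\R$ such that:
\begin{enumerate}
\item $\mu_k(\alpha)+\mu_k(\beta)-k\le\mu_k(\alpha\beta)\le\mu_k(\alpha)+\mu_k(\beta)$;
\item $0\le\mu_k(\beta)+\mu_k(\beta^{-1})\le k$;
\item if $\beta$ splits at $k$, then $\mu_k(\beta)=w_k(\beta)$, and $\mu_k(\alpha\beta)=\mu_k(\beta\alpha)=\mu_k(\alpha)+w_k(\beta)$ for all $\alpha$;
\item if $\beta$ is planar, then $|\mu_k(\beta)|\le k$.
\end{enumerate}
\end{prop}

\begin{prop}\label{zeta}
Take $r=1/|x|$. Let $d\ge1$, $n\ge2$ and $N=(d+1)n$. There is a homogeneous quasimorphism $\zeta\colon B_N\to\R$, of defect at most $4n$, such that:
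\begin{enumerate}
\item if $\beta\in A_N$ splits at $n,2n,\dots,dn$, then $\zeta(\beta)=\frac1d\sum_{i=1}^dw_{in}(\beta)$;
\item $\zeta$ vanishes on braids supported in a disk containing at most $n$ of the base points.
\end{enumerate}
\end{prop}

Both proofs use the following construction.

\begin{construct}\label{freeze}
Let $P_i$ be the closed coordinate disk of radius $1/10$ about $(0,i-\frac12)$. Let $\eta$ be a nonnegative $2$--form on $C$ consisting of translates of one bump of mass $1$, one in the interior of each $P_i$. For $0<\eps<1$ put
$$\omega=dr\wedge d\theta,\qquad\omega_\eps=(1-\eps)\eta+\eps\omega.$$
Each band $\{i-1<r<i\}$ has $\omega_\eps$--area $1$.

Let $\Gamma$ be the group of $\omega$--preserving diffeomorphisms of $C$ which are isotopic to the identity with compact support, and which permute the $P_i$, acting by a translation near each. Elements of $\Gamma$ preserve every $\omega_\eps$. By Moser's theorem they are isotopic to the identity through $\omega_\eps$--preserving maps with compact support, and the natural map $\Gamma\to A$ is onto. We normalize Hamiltonians to vanish near $r=0$, and record two facts.

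(a) \emph{The kernel.} Suppose $\phi\in\Gamma$ gives the trivial braid. As a mapping class of $C\setminus\bigcup P_i$ it is a product of twists about the $\partial P_i$. By Moser's theorem $\phi=T\psi$, where $T\in\Gamma$ is supported in small disks around finitely many $P_i$, and $\psi$ is the end of an $\omega$--preserving isotopy with compact support in $C\setminus\bigcup P_i$. With respect to $\omega_\eps$, the map $T$ is generated by a Hamiltonian vanishing on all the circles $r\in\Z$. The map $\psi$ is generated by $\eps H$, for a bounded function $H$ independent of $\eps$.

(b) \emph{Split braids.} A braid $\beta$ which splits at $k$ is represented by some $\phi\in\Gamma$ with compact support in $C\setminus\{r=k\}$. Choose an $\omega_\eps$--preserving isotopy to $\phi$ which is stationary near $r=k$. Its Hamiltonian is a constant $h_s$ on this circle, and Hamilton's equation gives $h_s=\int_{r<k}\dot\theta\,\omega_\eps$. The total change in $\theta$ along a trajectory depends only on $\phi$. On $P_i$ it is the winding number of the corresponding strand. Therefore
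$$\int_0^1h_s\,ds=w_k(\beta)+O(\eps).$$
If $\beta$ splits at several integers, one $\phi$ serves for all of them.
\end{construct}

\begin{proof}[Proof of Proposition~\ref{mu}]
Moser's theorem, applied band by band, identifies $(C,\omega_\eps)$ with $\{p>-k\}$, sending $r=k$ to the zero section. Let $\ell_\eps\colon\Gamma\to\R$ be the function given by Corollary~\ref{halfcylinder}. By (a), $\ell_\eps\to0$ on the kernel of $\Gamma\to A$ as $\eps\to0$. By (b), $\ell_\eps\to w_k$ on representatives of split braids.

Subadditivity gives
$$-\ell_\eps(\phi^{-1})\le\ell_\eps(\phi),\qquad\ell_\eps(\psi\phi\psi^{-1})\le\ell_\eps(\phi)+k.$$
So the elements $\phi$ for which $\ell_\eps(\phi^{\pm1})$ stay bounded as $\eps\to0$ form a normal subgroup of $\Gamma$. Now $A$ is normally generated by the loop of the first strand around $C$ and the half twist of strands $k+1$ and $k+2$. Both split at $k$, so this normal subgroup is all of $\Gamma$.

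Take the limit of $\ell_\eps$ along an ultrafilter converging to $\eps=0$. The limit is subadditive and vanishes on the kernel, so it descends to a function $\mu_k$ on $A$. Property (2) and the upper bound in (1) are inherited from $\ell_\eps$. The lower bound follows from $\mu_k(\alpha)\le\mu_k(\alpha\beta)+\mu_k(\beta^{-1})$.

If $\beta$ splits at $k$, then $\mu_k(\beta^{\pm1})=\pm w_k(\beta)$, and subadditivity gives (3). A planar braid is conjugate in $A$ to one supported in a disk in $\{r>k\}$, on which $\mu_k$ vanishes. Thus $\mu_k(\beta^{\pm1})\le k$, which gives (4).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{zeta}]
Let $\D$ be $\{0<r\le N\}$ with the circle $r=N$ collapsed to a point. Identify it radially with $\R^2$, keeping the base points fixed. Construction~\ref{freeze} applies equally in $\D$, and gives a group $\Gamma$ mapping onto $B_N$. The circles $r=n,2n,\dots,dn$ cut $(\D,\omega_\eps)$ into regions of area $n$. Let $\Phi_\eps$ be given by Theorem~\ref{link}. Its defect is at most $2N/d\le4n$.

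By (a), $\Phi_\eps\to0$ on the kernel of $\Gamma\to B_N$. By (b), it converges to the value in (1) on representatives of split braids. The elements on which $\Phi_\eps$ stays bounded form a normal subgroup. The half twist of the first two strands splits at every multiple of $n$ and normally generates $B_N$, so this subgroup is $\Gamma$.

An ultralimit of the $\Phi_\eps$ is therefore a homogeneous quasimorphism which vanishes on the kernel. Such a quasimorphism descends to the quotient, with the same defect. This gives $\zeta$ and (1). A braid as in (2) is conjugate to one supported in a disk in $\{r<n\}$, so (2) follows from (1).
\end{proof}

We abbreviate $\mu_k(\beta(f,X))$ to $\mu_k(f,X)$, and likewise for $\zeta$.

\subsection{Uniform estimates}

A single homeomorphism can trace arbitrarily long braids on a fixed number of strands. Nevertheless our two functions obey linear bounds.

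\begin{lem}\label{uniform}
\begin{enumerate}
\item Let $f$ have compact support in $C$. There is $M$ such that $|\mu_k(f,X)|\le Mk$ for all $k$ and all configurations $X$ with at least $k$ points.
\item Let $f$ have compact support in $\R^2$. Fix $d$ and a probability measure $m$ without atoms, and let $X$ consist of $N=(d+1)n$ independent points with law $m$. There is $M$ such that $|\zeta(f,X)|\le Mn$ with probability tending to $1$, as $n\to\infty$ through even integers.
\end{enumerate}
\end{lem}

\begin{proof}
We first bound the braids of two simple kinds of path.

A \emph{turn} is a path in which $r$ is constant on each strand, and each moving point is alone on its circle and changes $\theta$ by less than $1$. Its braid splits everywhere, and each strand winds at most once. Hence $|\mu_k|\le k$ and $|\zeta|\le N$.

A \emph{slide} is a path in which $\theta$ is constant on each strand. Its braid stays in $0\le\theta<1$, so it is planar, and $|\mu_k|\le k$. To bound $\zeta$, increase the $\theta$--coordinates slightly to make them distinct; this does not change the braid. By convexity, the braid then depends only on the initial and final orders of the points. Divide the $N$ positions into $2d+2$ consecutive blocks of size $n/2$. Any permutation is a product of at most $(2d+2)^2$ permutations, each involving only two adjacent blocks. Indeed, one pass from left to right carries the correct points into the last block, and we repeat with the other blocks. So the braid is a product of at most $(2d+2)^2$ braids on which $\zeta$ vanishes, and $|\zeta|\le4n(2d+2)^2$.

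By a \emph{box} we mean an open coordinate rectangle in $C$ or, for (2) only, an open round disk. Suppose $f$ has compact support in a box $U$, and $X,fX\subset C$. We can join $X$ to $fX$ by three slides and two turns, moving only points in $U$ and keeping them in $U\cap C$. The first slide makes these points alone on their circles, and the last does the same, in reverse, for $fX$. In between, we turn to make their angles distinct, slide to the required radii, and turn to the required angles.

This path differs from the track of the isotopy by a loop supported in $U$. That loop gives a braid supported in a disk with $\#(X\cap U)$ base points, and the braid is planar if $U$ is a rectangle. It follows that $|\mu_k(f,X)|\le11k$ when $U$ is a rectangle. It also follows that $|\zeta(f,X)|\le M_dn$ whenever $\#(X\cap U)\le n$, with $M_d$ depending only on $d$.

Assertion (1) now follows by fragmenting $f$ into elements supported in rectangles.

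For (2), write $f=f_1\cdots f_q$, where $f_i$ has compact support in a disk $V_i$ with $m(V_i)<1/(d+1)$. With probability tending to $1$, each $V_i$ contains at most $n$ points of $X$. Put $u_i=f_1\cdots f_i$, with $u_0=1$. Then
$$u_i=(u_{i-1}f_iu_{i-1}^{-1})\,u_{i-1}.$$
The element in parentheses is supported in the disk $u_{i-1}V_i$, which contains at most $n$ points of $u_{i-1}X$. Fragment it into elements supported in boxes inside that disk. Each of these is applied to a configuration with at most $n$ points in its box. The fragmentation does not depend on $n$ or $X$, and almost surely no intermediate configuration contains $0$. Summing the bounds and the defects proves (2).
\end{proof}

\section{Actions with an invariant measure}

In this section we evaluate the functions of Section 3 along the surface relation, on a random configuration whose law is invariant. Each generator occurs once with each sign, and its two contributions cancel on average.

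\subsection{Reductions and averaging}

Let $m$ be an invariant Radon measure. For $\delta>0$, the atoms of mass at least $\delta$ form an invariant, closed, discrete set. If $m$ has at least two atoms, then for small $\delta$ this set either is infinite, or is finite with at least two points. In the second case Lemma~\ref{twopoints} applies. If $m$ has just one atom we may discard it.

So for Theorem A we may assume that there is an invariant infinite closed discrete set, or an invariant infinite Radon measure without atoms. For Theorem B we may assume that $m$ is a probability measure without atoms. Put $e=\eu(\rho)$. Since we may reverse the orientation of $\Sigma_g$, it is enough to bound $e$ from above.

\begin{construct}\label{relator}
For each of the $2g$ generators $a$, choose a lift $\hat a\in\hat G$, and choose $a'\in\hat G_0$ as in Lemma~\ref{topology}(2). Write the surface relator as $s_{4g}\cdots s_1$, where each $s_i$ is a generator or its inverse. Define $\hat s_i$ and $s_i'$ accordingly, and put
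$$t_i=\hat s_i\cdots\hat s_1,\qquad t_i'=s_i'\cdots s_1',\qquad t_0=t_0'=1.$$
Then $t_{4g}=z^e$, and $t_i'$ has the same lifted germ at infinity as $t_i$. Choose an open round disk $K$ containing the support of each homeomorphism $t_i't_i^{-1}$, and such that $t_{4g}'z^{-e}$ is trivial outside $K$. Choose an open round disk $K'$ containing $K$ and every $a'(K)$.

Let $X$ be a finite or closed discrete set such that all the sets $X_i=t_iX$ miss $0$. Put $X_i'=t_i'X$. Then $X_i$ and $X_i'$ agree outside $K$, and have the same number of points in $K$. If $s_p=a$ and $s_q=a^{-1}$, put
$$Y_a=X_{p-1},\qquad Y_a^*=X_q.$$
Thus the letter $a$ carries $Y_a$ to $aY_a$, and the letter $a^{-1}$ carries $aY_a^*$ to $Y_a^*$.

We will need to compare $X_i$ with $X_i'$ for $i=p-1$ and $i=q$. Choose $v$ with compact support in $K\setminus\{0\}$ such that $vX_i'=X_i$. Then $v'=a'va'^{-1}$ has compact support in $K'\setminus\{0\}$, and for finite $X$,
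\begin{equation}\label{compare}
\beta(a',X_i)\,\beta(v,X_i')=\beta(v',a'X_i')\,\beta(a',X_i').
\end{equation}
Here $a'X_i'$ is $X_p'$ or $X_{q-1}'$, respectively.
\end{construct}

\begin{lem}\label{average}
Let $X$ be random, with $\rho$--invariant law, and let $F_a$ be real measurable functions. Suppose that with probability at least $1-\delta$ we have $|F_a(X_i)|\le M$ for all $a$ and $i$, and also
$$\sum_a\bigl(F_a(Y_a)-F_a(Y_a^*)\bigr)\ge\kappa.$$
Then $\kappa(1-\delta)\le4gM\delta$.
\end{lem}

\begin{proof}
Truncate each $F_a$ to take values in $[-M,M]$. The sum then has expectation zero, because $Y_a$ and $Y_a^*$ have the same law. It is at least $\kappa$ on the given event, and at least $-4gM$ everywhere.
\end{proof}

\subsection{Infinite measures}

In this subsection $r=|x|$. We first extend $\mu_k$ to infinite configurations.

\begin{lem}\label{infinite}
Let $a'\in\hat G_0$ be trivial near $0$, and let $X\subset C$ be infinite, closed and discrete in $\R^2$. Then $\mu_k(a',Y)$ has the same value for all sufficiently large finite subsets $Y\subset X$. Denote it by $\mu_k(a',X)$. For each closed round disk $B$ there is $M=M(a',B)$ such that
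$$|\mu_k(a',X)|\le Mk\quad\text{whenever}\quad\#(X\cap B)\ge k.$$
\end{lem}

\begin{proof}
Suppose $\#(X\cap B)\ge k$, and write $a'=fh$ as in Lemma~\ref{topology}(3). If $Y\supset X\cap B$, then Lemma~\ref{split}(1) and Proposition~\ref{mu}(3) give $\mu_k(a',Y)=\mu_k(f,hY)$. Points of $hY$ beyond the support of the isotopy $f$ only add stationary strands at the end, and do not change the element of $A$. This proves the first assertion. The second follows from Lemma~\ref{uniform}(1).
\end{proof}

Any identity or inequality among finitely many values of $\mu_k$ passes to infinite configurations, by taking $Y$ large.

\begin{thmA}
If $\rho\colon\pi_1(\Sigma_g)\to\homeo^+(\R^2)$ preserves a Radon measure of infinite total mass, then $|\eu(\rho)|\le2g-2$. Every integer in this range is attained by a real analytic action preserving Lebesgue measure.
\end{thmA}

\begin{proof}
Fix an integer $b\ge2$. We claim there is a closed round disk $B$ with the following property. For every $\delta>0$ there are an integer $j\ge1$, and a random infinite closed discrete set $X\subset C$ with invariant law, such that with $k=bj$ the event
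\begin{equation}\label{good}
\#(X_i\cap K')\le j\quad\text{and}\quad\#(X_i\cap B)\ge k\qquad(0\le i\le4g)
\end{equation}
has probability at least $1-\delta$.

If there is an invariant infinite closed discrete set, choose the origin outside it before making Construction~\ref{relator}. Let $X$ be that set, and choose first $j$ and then $B$. If $m$ has no atoms, choose $B$ with $m(B)>b(m(K')+1)$. Let $X$ be the Poisson process of intensity $\lambda m$, and put $j=\lceil\lambda(m(K')+1)\rceil$. By the law of large numbers, the probability of \eqref{good} tends to $1$ as $\lambda\to\infty$. This proves the claim.

Put $\nu=\mu_k-\mu_j$. Proposition~\ref{mu} gives
$$\nu(\alpha\beta)\le\nu(\alpha)+\nu(\beta)+j,\qquad\nu(\beta)+\nu(\beta^{-1})\le k.$$
Assume \eqref{good}. By Lemma~\ref{split}(2), an element trivial outside $K'$ traces on each $X_i'$ a braid which splits at $j$ and at $k$, with $w_j=w_k$. Multiplication by such a braid does not change $\nu$. Together with Lemma~\ref{split}(3), this gives
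$$\nu(t_{4g}',X)=(k-j)e.$$
It also gives $\nu(a',X_i')=\nu(a',X_i)$ for the indices in \eqref{compare}. Define $F_a(Y)=\nu(a',Y)$. Then
\begin{align*}
(k-j)e&\le\sum_{i=1}^{4g}\nu(s_i',X_{i-1}')+4gj\\
&\le\sum_a\bigl(F_a(Y_a)-F_a(Y_a^*)\bigr)+2gk+4gj.
\end{align*}

By Lemma~\ref{infinite}, on the event \eqref{good} we have $|F_a(X_i)|\le Mk$, where $M$ depends on $B$ but not on $\delta$. Apply Lemma~\ref{average} to the functions $F_a/k$ and let $\delta\to0$. We find
$$(1-1/b)\,e\le2g+4g/b.$$
Letting $b\to\infty$ gives $e\le2g$.

A connected cover of $\Sigma_g$ of degree $D$ has genus $D(g-1)+1$, and the restricted action has Euler number $De$. Hence $De\le2D(g-1)+2$ for all $D$, and $e\le2g-2$.

Conversely, each integer of absolute value at most $2g-2$ is the Euler number of a representation in $\mathrm{PSL}(2,\R)$ \cite{Goldman}. The inclusion of $\mathrm{PSL}(2,\R)$ in the homeomorphism group of the hyperbolic plane is an isomorphism on $\pi_1$, so the planar action has the same Euler number. Finally, $x\mapsto2x/\sqrt{1-|x|^2}$ is a real analytic area-preserving diffeomorphism from the Poincar\'e disk to $\R^2$.
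\end{proof}

\subsection{Finite measures}

In this subsection $r=1/|x|$, so the first strands are those nearest infinity. The function $\zeta$ has a defect which is small compared with its value on the full rotation. It is not controlled on elements which twist rapidly near infinity, but subtracting $\mu_n$ cancels exactly that contribution.

\begin{thmB}
If $\rho\colon\pi_1(\Sigma_g)\to\homeo^+(\R^2)$ preserves a nonzero finite Borel measure which is not concentrated at one point, then $\eu(\rho)=0$.
\end{thmB}

\begin{proof}
We may assume that $m$ is a probability measure without atoms. Fix $d$, let $n$ be even, and let $X$ consist of $N=(d+1)n$ independent points with law $m$. We say that an event is \emph{likely} if its probability tends to $1$ as $n\to\infty$.

By Lemma~\ref{split}(3) and Proposition~\ref{zeta}(1), $\zeta(z^e,X)=eN/2$. Since $\zeta$ is homogeneous with defect at most $4n$,
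\begin{equation}\label{zetasum}
\frac{eN}2\le\sum_a\bigl(\zeta(\hat a,Y_a)-\zeta(\hat a,Y_a^*)\bigr)+16gn.
\end{equation}
Choose a closed round disk $B$ with $m(\R^2\setminus B)<1/(d+1)$, containing the support of $m$ if that is compact. For each generator, Lemma~\ref{topology} gives
$$\hat a=ua'=ufh,$$
where $u$ has compact support in $\R^2$, $f$ has compact support in $C$, and $h$ is trivial on $B\setminus\{0\}$. These factors do not depend on $n$.

Suppose first that $m$ has compact support. Then $\zeta(\hat a,X)=\zeta(uf,X)$ almost surely. By Lemma~\ref{uniform}(2), this is likely to be at most $Mn$ in absolute value, with $M$ independent of $n$. Apply Lemma~\ref{average} to \eqref{zetasum} divided by $n$, and let $n\to\infty$. We obtain $(d+1)e/2\le16g$. As $d$ is arbitrary, $e\le0$.

Now suppose the support is not compact, and take $d$ so large that $m(\R^2\setminus K')>1/(d+1)$. It is likely that each $X_i$ has at least $n$ points outside $K'$. In that case, by Lemma~\ref{split}(1), an element trivial outside $K'$ traces on each $X_i'$ a braid which splits at $n$ with $w_n=0$. So $\mu_n(t_{4g}',X)=en$, and $\mu_n(a',X_i')=\mu_n(a',X_i)$ for the indices in \eqref{compare}. The lower bounds in Proposition~\ref{mu}(1) and (2) give
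$$en\ge\sum_a\bigl(\mu_n(a',Y_a)-\mu_n(a',Y_a^*)\bigr)-4gn.$$
Subtract this from \eqref{zetasum}, and put $F_a(Y)=\zeta(\hat a,Y)-\mu_n(a',Y)$. It is then likely that
\begin{equation}\label{difference}
\frac{(d-1)e}2\,n\le\sum_a\bigl(F_a(Y_a)-F_a(Y_a^*)\bigr)+20gn.
\end{equation}

It remains to bound $F_a$. It is likely that $X$ has at most $n$ points outside $B$. By Lemma~\ref{split}(2), the braid $\beta(h,X)$ then splits at $n,2n,\dots,dn$, with the same total winding $w$ at each. Therefore
$$\zeta(h,X)=w=\mu_n(h,X).$$
These two terms cancel in $F_a$, leaving
$$|F_a(X)|\le|\zeta(uf,hX)|+|\mu_n(f,hX)|+4n.$$
The points of $hX$ are independent with law $h_*m$, which has no atoms. By Lemma~\ref{uniform} it is likely that $|F_a(X)|\le Mn$, with $M$ independent of $n$. The same holds for each $X_i$, which has the same law as $X$.

Lemma~\ref{average} and \eqref{difference} now give $(d-1)e/2\le20g$. Letting $d\to\infty$, we conclude again that $e\le0$.
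\end{proof}

\subsection{Arbitrary groups}

\begin{cor}\label{groups}
Let a group $\Pi$ act on $\R^2$ by orientation-preserving homeomorphisms, preserving a nonzero Radon measure $m$ which is not concentrated at one point.
\begin{enumerate}
\item The Euler class in $H^2(\Pi;\R)$ is represented by a cocycle of sup norm at most $1/2$.
\item This class vanishes if $m$ is finite, or if $\Pi$ is amenable.
\end{enumerate}
For the group of all orientation-preserving homeomorphisms preserving Lebesgue measure, the norm of the class is exactly $1/2$.
\end{cor}

\begin{proof}
Every class $\sigma\in H_2(\Pi;\Z)$ is represented by a map of a closed oriented surface without sphere components. Its $\ell^1$ seminorm is the infimum of $-2\chi(\Sigma)/D$ over such surfaces $\Sigma$ representing a positive multiple $D\sigma$ \cite[Chapter 1]{scl}. By Theorems A and B, the Euler class takes a value of modulus at most $\frac12\|\sigma\|_1$ on $\sigma$, and the value is zero if $m$ is finite. The bound passes to real cycles by rational approximation, and the Hahn--Banach theorem gives (1). Amenable groups have no real bounded cohomology in positive degrees, which completes (2). Fuchsian actions attain the bound.
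\end{proof}

\section{Real analytic actions}

Calegari's smooth examples write a compactly supported twist as a commutator in two different ways. We use instead an analytic twist of bounded displacement, and obtain the second commutator from the classification of analytic annuli.

\subsection{Unboundedness of the Euler class}

We use the following consequence of the Grauert--Morrey embedding theorem and Whitney approximation: a $C^\infty$ diffeomorphism between real analytic manifolds is homotopic to a real analytic diffeomorphism \cite[Chapter 2, \S5]{Hirsch}.

\begin{thmC}
For every $g\ge2$ and every integer $n$ there is an action of $\pi_1(\Sigma_g)$ on $\R^2$ by real analytic diffeomorphisms with Euler number $n$.
\end{thmC}

\begin{proof}
It suffices to treat $g=2$, since further generators can act trivially. Identify $\R^2$ with $\mathbb C$, let $r=|x|$, and define analytic diffeomorphisms
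$$\alpha(x)=x\,e^{2\pi in\varphi(r)},\qquad\varphi(r)=\tfrac12\log_2(1+r^2),\qquad\gamma(x)=2x.$$
The commutator $w=\alpha^{-1}\gamma^{-1}\alpha\gamma$ rotates the circle of radius $r$ through $n\psi(r)$ turns, where
$$\psi(r)=\varphi(2r)-\varphi(r)=1+\tfrac12\log_2\Bigl(1-\frac3{4(1+r^2)}\Bigr)=1+O\Bigl(\frac1{1+r^2}\Bigr).$$
Since $n$ is an integer, $|w(x)-x|$ is bounded by some constant $M$.

Let $T(x)=x+M+1$ and $f=wT$. Then $\operatorname{Re}f(x)\ge\operatorname{Re}x+1$, so $f$ generates a free, properly discontinuous action. The quotient $\R^2/\langle f\rangle$ is an oriented analytic surface with fundamental group $\Z$, and hence is an open annulus. Choose an orientation-preserving analytic diffeomorphism $\R^2/\langle T\rangle\to\R^2/\langle f\rangle$ taking the generator $T$ to the generator $f$. It lifts to an analytic $\delta\in G$ with $\delta T\delta^{-1}=f$. Therefore
$$(\alpha^{-1}\gamma^{-1}\alpha\gamma)(T\delta T^{-1}\delta^{-1})=1,$$
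and we have an analytic action of $\pi_1(\Sigma_2)$.

We compute its Euler number using lifted germs at infinity. Let $w_0$ and $T_0$ be the lifts of $w$ and $T$ whose angular displacement tends to $0$ at infinity. Lift $\alpha$ so that it adds $n\varphi(r)$ to $\theta$, and lift $\gamma$ so that it preserves $\theta$. The commutator of these lifts adds $n\psi(r)$ to $\theta$, so it equals $z^nw_0$.

For any lift $\hat\delta$ we have $\hat\delta T_0\hat\delta^{-1}=z^jw_0T_0$ for some integer $j$. We claim that $j=0$. Let $l$ be the image under $\delta$ of a ray far out on the positive real axis. It is the union of the forward $f$--iterates of a compact arc. So the real part tends to $+\infty$ along $l$, and we may assume that $l$ lies in the right half plane. Thus $l$ has a lift contained in $|\theta|<1/4$. Since $T_0$ maps each lift of the real ray into itself, $z^jw_0T_0$ maps this lift of $l$ into itself. But the angular displacement of $w_0T_0$ tends to $0$. Hence $j=0$.

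The lifted relator is therefore $z^nw_0T_0\hat\delta T_0^{-1}\hat\delta^{-1}=z^n$, and the Euler number is $n$.
\end{proof}

Corollary~\ref{groups} and \cite[Theorem D]{Cal} suggest a common extension, which the methods here do not decide.

\begin{qn}
Does the real Euler class vanish for every $C^1$ action of an amenable group on the plane, even when there is no invariant Radon measure?
\end{qn}

\end{document}
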